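\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}

\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Mid}{Mid}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title[Optimal-depth local encoders]{Optimal-depth local encoders for stabilizer codes in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mathcal{C}$ be a stabilizer code whose qubits lie on a $D$-dimensional grid of side $L$ and whose generators have bounded range. Neither translation invariance nor topological order is assumed. We give a polynomial-time algorithm that finds an ancilla-free nearest-neighbor Clifford circuit encoding $\mathcal{C}$. Its depth is $L+O(1)$ if $D=2$ and $O(L)$ if $D=3$, in place of the earlier general bounds $O(L^2)$ and $O(L^3)$. In the worst case, the first bound is optimal up to an additive constant and the second up to a constant factor. The algorithm only needs an area law, and we show that the worst-case Clifford depth of stabilizer states with an area law is $\Theta(L^{D-2})$ for every $D\geq 3$.
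\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is about the time needed to encode quantum information when only neighboring qubits may interact. We take for granted the basic facts about Pauli operators, Clifford unitaries and stabilizer codes, which may be found in~\cite{AG04,Gottesman97}. Suppose that each \emph{site} of the grid $\Lambda=[L]^D$, where $[L]=\{1,\ldots,L\}$, holds $q$ qubits. A stabilizer code on these qubits has \emph{range} $w$ if its stabilizer group has generators such that any two sites in the support of a generator differ by at most $w$, modulo $L$, in every coordinate. This allows both open and periodic boundary conditions. We regard $D$, $q$ and $w$ as constants and speak of a \emph{local code}.

A \emph{local circuit} is a sequence of layers of gates with disjoint supports, where a gate acts on one qubit, or on two qubits whose sites are equal or adjacent in $\Lambda$. There are no wrap-around edges, no ancillas and no measurements. The \emph{depth} is the number of layers. In a local \emph{Clifford} circuit, every one- or two-qubit Clifford unitary counts as one gate\footnote{In particular, a SWAP is one gate. Allowing only CNOT and one-qubit gates changes the depth by a constant factor.}. An \emph{encoder} of a code with $k$ logical qubits is a circuit that maps the states of some $k$ \emph{input} qubits, with all other qubits set to $|0\rangle$, onto the code space. For $k=0$, it prepares a stabilizer state.

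Information travels at most one site per layer, and Bravyi, Hastings and Verstraete~\cite{BHV06} showed that this forces depth $\Omega(L)$ for topological codes such as the toric code. Matching upper bounds have been found one family at a time. The encoder of Dennis et al.~\cite{DKLP02} for the surface code has depth $O(L^2)$. Higgott et al.~\cite{Higgott21} reached $O(L)$ for the surface and toric codes and for the three-dimensional surface code. Through the classification in~\cite{BDP12}, their result extends to translation-invariant topological codes in the plane. Claes~\cite{Claes25} obtained depth $L+O(1)$, with CNOT gates, for the rotated surface code. Chen, Yan and Cui~\cite{CYC24} prepared a ground state of the X-cube model in linear depth, and a family of codes containing this model is treated in~\cite{HLY25}. Chen et al.~\cite{Chen24} built circuits for many gapped phases and asked about type-II fracton models, of which Haah's cubic code~\cite{Haah11} is the standard example. More recently, Kim, Kitaev and Ranard~\cite{KKR26} prepared ground states of commuting Hamiltonians on a ball of radius $r$ in depth $O(r)$, using ancillas. They assume a form of local topological order that is meant to exclude fractons and domain walls.

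Much less is known without such structure. Every Clifford unitary on $n$ qubits has a circuit of depth $O(n)$ on a line~\cite{Maslov07}, which gives depth $O(L^D)$. A recent construction of isometric tensor networks for local stabilizer states in the plane~\cite{Iso26} also leads to depth $O(L^2)$. To our knowledge, no better order of growth was known for arbitrary local codes. We show that the lower bound $\Omega(L)$ can be matched for all of them in two and three dimensions.

\begin{theorem}\label{thm:main}
Fix $D\geq 2$, $q$ and $w$. Given a stabilizer code of range $w$ on $[L]^D$, algorithm \texttt{Disentangle} (see Section~\ref{sec:algorithm}) finds in polynomial time a local Clifford encoder with
\begin{itemize}
\item[(a)] depth $L+O(1)$ and $O(L^2\log L)$ gates, if $D=2$;
\item[(b)] depth $O(L^{D-2})$, if $D\geq 3$. In particular, the depth is $O(L)$ if $D=3$.
\end{itemize}
On the other hand, there is a code of range $1$ whose local encoders, Clifford or not, all have depth at least $D(L-1)/2$.
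\end{theorem}

Note that the leading term in (a) depends on neither $q$ nor $w$. The locality of the generators enters the proof only through an \emph{area law}, defined in Section~\ref{sec:prelim}. For a state, an area law with coefficient $\alpha$ says that every box with sides at most $\ell$ has entanglement entropy at most $\alpha\ell^{D-1}/2$. Under this weaker hypothesis, our exponent is best possible in every dimension.

\begin{theorem}\label{thm:area}
For any fixed $\alpha$, parts (a) and (b) of Theorem~\ref{thm:main} hold for all stabilizer codes that obey an area law with coefficient $\alpha$. Conversely, let $D\geq 3$, $L\geq 2$, $q=1$ and $a\in[L]$. There is a stabilizer state that obeys an area law with coefficient $2a$ and whose preparation by a local Clifford circuit requires depth $\Omega(a^2L^{D-2})$. Preparing it to within trace distance $1/4$ by an arbitrary local circuit requires depth $\Omega(a^2L^{D-2}/\log L)$. The constants in both lower bounds depend only on $D$.
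\end{theorem}

Thus an area law guarantees linear depth for stabilizer states in dimensions two and three, and in no higher dimension.

Informally, the algorithm builds the inverse of the encoder. It works upwards in a tree of nested boxes and decouples in each box all but a number of qubits proportional to the boundary. The remaining qubits are passed to the parent. The unitary needed in a box of side $\ell$ may be arbitrary, but it involves only $O(\ell^{D-1})$ qubits, so the other qubits of the box can be borrowed to apply it in parallel. In the plane, we also order the work from the center to the corners. The qubits that start farthest from the center then wait only a constant number of layers.

Several ingredients have earlier sources. The recursion is nested dissection~\cite{George73}, which Gosset et al.~\cite{GGKS24} used to simulate planar Clifford circuits classically. Decoupling qubits scale by scale is the principle of entanglement renormalization~\cite{AV08}, made local for the toric code in~\cite{Higgott21}. F\"urer, Hoppen and Trevisan~\cite{FHT20} diagonalize a symmetric form along a tree decomposition by keeping the rows that cannot yet be eliminated in a buffer no larger than a bag. We use the same device for the symplectic form, in a version close to the normal form of~\cite{Fattal04} and to the disentangling lemma of~\cite{BPT10}.

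We end the introduction with an application. It covers Haah's code and the X-cube model on a torus of any side, as well as the layer codes of Williamson and Baspin~\cite{WB24}, all of which have $k=O(L)$.

\begin{corollary}\label{cor:inputs}
Let $D\in\{2,3\}$. A local code with $k$ logical qubits has a local Clifford encoder of depth $O(L)$ for any prescribed set of $k$ input qubits. If $k=O(L^{(D+1)/2})$, then the logical Pauli operators that correspond to the inputs may be prescribed as well.
\end{corollary}

Our circuits touch a qubit many times, so they are not \emph{sequential} in the sense of~\cite{Chen24}, and we make no claim of fault tolerance.

Section~\ref{sec:prelim} collects the facts we need about cut ranks and local circuits. Section~\ref{sec:algorithm} presents the algorithm, and Section~\ref{sec:example} works through a small instance. Correctness is the subject of Section~\ref{sec:correct}. Section~\ref{sec:depth} contains the upper and lower bounds on the depth and completes the proofs.

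\section{Cut ranks and local circuits}\label{sec:prelim}

Let $Q=\Lambda\times[q]$ be the set of qubits. We call $(x,1)$ the \emph{top qubit} of the site $x$. Where a set of qubits is expected, a set of sites stands for all the qubits on them. A \emph{box} $B\subseteq\Lambda$ is a product of $D$ intervals, its \emph{sides} are their cardinalities, and $|B|$ is its number of sites.

For $A\subseteq Q$, the Pauli operators supported in $A$, taken up to phase, form a vector space $V_A$ over $\F_2$, with two dimensions per qubit. Commutation defines a symplectic form on $V_A$, and every symplectic automorphism of $V_A$ is induced by a Clifford unitary on $A$. A stabilizer group determines an isotropic subspace $S\subseteq V_Q$. Let $\pi_A:V_Q\to V_A$ be the restriction map and let $S_A=S\cap V_A$. The \emph{cut rank} of $A$ is
\begin{equation}\label{eq:cutrank}
\lambda(A)=\dim\pi_A(S)-\dim S_A=\dim S-\dim S_A-\dim S_{Q\setminus A}.
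\end{equation}
For a stabilizer state, this is twice the entanglement entropy of $A$~\cite{Fattal04}. The code obeys an \emph{area law with coefficient $\alpha$} if $\lambda(B)\leq\alpha\ell^{D-1}$ for every $\ell$ and every box $B$ with sides at most $\ell$. A qubit $v$ is \emph{settled} if $\lambda(\{v\})=0$, and it is \emph{active} otherwise.

\begin{lemma}\label{lem:cutrank}
The cut rank has the following properties.
\begin{itemize}
\item[(a)] $\lambda(A)=\lambda(Q\setminus A)$ and $\lambda(Q)=0$.
\item[(b)] Applying to the code a Clifford unitary supported in $A$, or in $Q\setminus A$, does not change $\lambda(A)$.
\item[(c)] If $A$ and $A'$ are disjoint, then $\lambda(A\cup A')\leq\lambda(A)+\lambda(A')$.
\item[(d)] If $R\subseteq A$ contains all active qubits of $A$, then $\lambda(R)\leq\lambda(A)$.
\item[(e)] A code of range $w$ obeys an area law with coefficient $4Dqw$.
\end{itemize}
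\end{lemma}

\begin{proof}
Parts (a) and (b) are clear from the last expression in~\eqref{eq:cutrank}. Part (c) holds because $\pi_{A\cup A'}(S)\subseteq\pi_A(S)\oplus\pi_{A'}(S)$ and $S_A\oplus S_{A'}\subseteq S_{A\cup A'}$. For (d), the set $Q\setminus R$ is obtained from $Q\setminus A$ by adding settled qubits, so (a) and (c) apply.

For (e), let $B$ be a box with sides at most $\ell$. Let $B'$ consist of the sites of $B$ that have some coordinate among the first $w$ or the last $w$ elements of the corresponding interval, so that $|B'|\leq 2Dw\ell^{D-1}$. If a generator is not supported in $B$, then its restriction to $B$ is supported in $B'$. Hence $\pi_B(S)\subseteq S_B+V_{B'}$ and $\lambda(B)\leq 2q|B'|$.
\end{proof}

The next lemma is the elimination step. It moves everything that ties a set to its complement into a buffer $P$.

\begin{lemma}\label{lem:buffer}
Let $P\subseteq R\subseteq Q$, where $|P|\geq\lambda(R)$. One can find in polynomial time a Clifford unitary on $R$ after whose application every qubit of $R\setminus P$ is settled.
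\end{lemma}

\begin{proof}
Let $N=\pi_R(S)$. For $z\in S_R$ and $y\in S$ we have $\langle z,\pi_R(y)\rangle=\langle z,y\rangle=0$, so $S_R$ lies in the radical of $N$. Extend a basis $z_1,\ldots,z_s$ of $S_R$ to a basis $z_1,\ldots,z_{s+t}$ of the radical. A complement of the radical in $N$ is nondegenerate, so it has a symplectic basis, consisting of $u$ pairs, say. Then $\lambda(R)=t+2u$.

Number the qubits of $R$ so that qubits $s+1,\ldots,s+t+u$ lie in $P$, which is possible because $t+u\leq|P|$. The symplectic Gram--Schmidt process extends our basis of $N$ to a symplectic basis of $V_R$. Therefore some Clifford unitary on $R$ sends $S_R$ to $\langle Z_1,\ldots,Z_s\rangle$ and $N$ to
$$\langle Z_1,\ldots,Z_{s+t+u},\;X_{s+t+1},\ldots,X_{s+t+u}\rangle.$$
Afterwards, $\pi_{\{v\}}(S)=\langle Z_v\rangle=S_{\{v\}}$ for $v\leq s$, and $\pi_{\{v\}}(S)=0$ for $v>s+t+u$. In both cases $v$ is settled.
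\end{proof}

We also need to apply such a unitary quickly. Settled qubits may carry logical information, so the workspace must be allowed to be in an unknown state.

\begin{lemma}\label{lem:synthesis}
Let $W$ be a box with sides at most $\ell$, and let $U$ be a Clifford unitary on $m\leq|W|/3$ top qubits of $W$. One can find in polynomial time a local Clifford circuit inside $W$ that equals $U\otimes I$ up to a global phase and has depth
$$O\left(\ell+\sqrt{m}+m^2/|W|\right).$$
\end{lemma}

We prove this in the appendix. Without geometric constraints, optimal trade-offs between depth and workspace are due to Jiang et al.~\cite{Jiang20} for initialized workspace and to Folkertsma et al.~\cite{FMSS26} for workspace in an unknown state. On an $\ell\times\ell$ grid with $3m\leq\ell^2\leq m^2$, Wu et al.~\cite{Wu19} obtained depth $O(m^2/\ell)$ for CNOT circuits.

\section{The Algorithm}\label{sec:algorithm}

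By Lemma~\ref{lem:cutrank}(e), it is enough to consider a code that obeys an area law with a constant coefficient $\alpha\geq 1$. Algorithm \texttt{Disentangle} produces a sequence of gates and updates the stabilizer group, including its signs, after each of them. The symbol $\lambda$ and the words ``active'' and ``settled'' always refer to the current group. The goal is to settle every qubit.

The algorithm uses a tree of boxes. The root $\Lambda$ has level $0$, and the $2^D$ children of a box are obtained by cutting each of its intervals into two halves that are as equal as possible. Put
$$\ell_j=L/2^j,\qquad b_j=\lceil\alpha(2\ell_j)^{D-1}\rceil,\qquad \rho_j=\lceil\ell_j^{2/3}\rceil.$$
Choose a constant $\ell^\ast\geq 2$, depending only on $D$ and $\alpha$, such that $\ell_j\geq\ell^\ast$ implies
\begin{equation}\label{eq:parameters}
3(2^D+1)b_j\leq(\ell_j/2)^D\qquad\text{and, if $D=2$,}\qquad 4b_j\leq\rho_j^2,\quad 10\rho_j\leq\ell_j.
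\end{equation}
The \emph{leaves} are the boxes of level $J$, where $J$ is the largest index with $\ell_J\geq\ell^\ast$. They have constant size. We assume that $J\geq 2$, since otherwise $L$ is bounded and any encoder will do. The sides of a box $B$ of level $j$ equal $\lfloor\ell_j\rfloor$ or $\lceil\ell_j\rceil$, so they lie between $\ell_j/2$ and $2\ell_j$. In particular, $\lambda(B)\leq b_j$ at the start.

For $D=2$ we need more notation. The four boxes of level $1$ are the \emph{quadrants}. Each contains one corner of $\Lambda$, and a step inside a quadrant is \emph{inward} if it leads away from that corner. For a box $B$ inside a quadrant, $\In(B,\rho)$ is the square where the $\rho$ innermost rows of $B$ meet its $\rho$ innermost columns. The union of $\In(H,\rho)$ over the four quadrants $H$ is a central square of side $2\rho$, denoted by $\Mid(\rho)$. For $1\leq j\leq J$, let $K_j$ be the union of the four boxes of level $j$ that contain a corner of $\Lambda$, and let $K_{J+1}=\emptyset$. Thus $\Lambda=K_1\supset K_2\supset\cdots\supset K_{J+1}$.

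Figure~\ref{fig:main} gives an outline of the algorithm. Its four procedures are defined next.

\begin{figure}[h]
{\tt
\begin{tabbing}
aaa\=aaa\=aaa\=aaa\=\kill
\> Disentangle($\mathcal{C}$)\\
\> {\bf input}: generators of a stabilizer code $\mathcal{C}$ with an area law\\
\> {\bf output}: a local Clifford encoder of $\mathcal{C}$\\
\>\> {\bf if} $D\geq 3$ {\bf then} Collapse($\Lambda$)\\
\>\> {\bf if} $D=2$ {\bf then for} $j$ {\bf from} $2$ {\bf to} $J+1$ {\bf do} Stage($j$)\\
\>\> map each one-qubit stabilizer to $+Z$ by a one-qubit gate\\
\>\> {\bf return} the inverse of the circuit produced
\end{tabbing}}
\caption{Outline of algorithm \texttt{Disentangle}.}\label{fig:main}
\end{figure}

\medskip
\noindent\textbf{Reduce.} The arguments of \texttt{Reduce}$(A,W,P)$ are a set $A$ of sites, a box $W\subseteq A$ and a set $P$ of top qubits of $W$. Let $R$ be the union of $P$ and the set of active qubits of $A$. The call is \emph{legal} if
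\begin{itemize}
\item[(i)] $\lambda(A)\leq|P|$, and
\item[(ii)] either $W=A$ is a leaf, or $R$ consists of at most $|W|/3$ top qubits of $W$.
\end{itemize}
In a legal call, $\lambda(R)\leq|P|$ by Lemma~\ref{lem:cutrank}(d). The procedure computes the unitary of Lemma~\ref{lem:buffer} and applies it by a local circuit inside $W$. In a leaf this takes constant depth, and otherwise Lemma~\ref{lem:synthesis} is used. By Lemma~\ref{lem:cutrank}(b), no qubit outside $R$ changes its status. Hence, after a legal call, all active qubits of $A$ lie in $P$.

\medskip
\noindent\textbf{Gather.} This procedure is used only for $D=2$. To \emph{slide} a qubit along a path $v_0,\ldots,v_r$ is to swap the top qubits of $v_0$ and $v_1$, then those of $v_1$ and $v_2$, and so on. The arguments of \texttt{Gather}$(F,B)$ are a box $B$ inside a quadrant and a set $F$ of top qubits of $B$. In each row of $B$, for $i=1,2,\ldots$ in this order, it slides the $i$th innermost qubit of $F$ in this row to the $i$th innermost site of the row. It then does the same in each column of $B$, with $F$ replaced by the set of new positions.

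\medskip
\noindent\textbf{Collapse.} For each box $B$ of level $j\geq 1$, fix a set $P(B)$ of $b_j$ top qubits of $B$, chosen inside $\In(B,\rho_j)$ if $D=2$. There is room for them by~\eqref{eq:parameters}. Let $P(\Lambda)=\emptyset$. The procedure in Figure~\ref{fig:collapse} is designed to confine the active qubits of $B$ to $P(B)$. For $D=2$ it is only called at levels $j\geq 2$.

\begin{figure}[h]
{\tt
\begin{tabbing}
aaa\=aaa\=aaa\=aaa\=\kill
\> Collapse($B$), where $B$ has level $j$\\
\>\> $W=B$\\
\>\> {\bf if} $j<J$ {\bf then}\\
\>\>\> Collapse($B'$) for each child $B'$ of $B$\\
\>\>\> {\bf if} $D=2$ {\bf then} Gather(active qubits of $B$, $B$) and set $W=\In(B,2\rho_j)$\\
\>\> Reduce($B,W,P(B)$)
\end{tabbing}}
\caption{Procedure \texttt{Collapse}.}\label{fig:collapse}
\end{figure}

\medskip
\noindent\textbf{Stage.} In the plane we keep one more buffer, at the center of the grid. For $2\leq j\leq J$, fix a set $P_j$ of $4b_j$ top qubits of $\Mid(\rho_j)$, and let $P_1=P_{J+1}=\emptyset$. The procedure in Figure~\ref{fig:stage} absorbs the region $K_{j-1}\setminus K_j$ into this buffer. The region consists of twelve boxes of level $j$ if $j\leq J$, and of four leaves if $j=J+1$. The buffer shrinks from one stage to the next, because it only has to hold what is tied to the corners $K_j$.

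\begin{figure}[h]
{\tt
\begin{tabbing}
aaa\=aaa\=aaa\=aaa\=\kill
\> Stage($j$)\\
\>\> $i=\min\{j,J\}$\\
\>\> Collapse($B$) for each box $B\subseteq K_{j-1}\setminus K_j$ of level $i$\\
\>\> Gather(active qubits of $H\setminus K_j$, $H$) for each quadrant $H$\\
\>\> Reduce($\Lambda\setminus K_j,\ \Mid(5\rho_i),\ P_j$)
\end{tabbing}}
\caption{Procedure \texttt{Stage}.}\label{fig:stage}
\end{figure}

So far the output is just a sequence of gates. We arrange it into layers in Section~\ref{sec:depth}.

\section{Example}\label{sec:example}

We illustrate the elimination steps on the surface code with $L=3$ and $q=1$. This grid is far below the threshold $\ell^\ast$, so we only show the unitaries of Lemma~\ref{lem:buffer} and leave out the routing. Number the sites $1,\ldots,9$ row by row, and write $X_{23}$ for $X_2X_3$, and so on. Then
$$S=\langle X_{1245},\,X_{5689},\,X_{23},\,X_{78},\,Z_{2356},\,Z_{4578},\,Z_{14},\,Z_{69}\rangle.$$
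We write $a\to b$ for the CNOT gate that sends $X_a$ to $X_{ab}$ and $Z_b$ to $Z_{ab}$. The boxes of level~$1$ are $\{1,2,4,5\}$, $\{7,8\}$, $\{3,6\}$ and $\{9\}$.

For $R=\{1,2,4,5\}$ we have $S_R=\langle X_{1245},Z_{14}\rangle$ and $\pi_R(S)=S_R\oplus\langle X_2,X_5,Z_{25},Z_{45}\rangle$. The form is nondegenerate on the second summand, so $(s,t,u)=(2,0,2)$ and two qubits can be settled. The gates $1\to2$, $1\to4$ and $1\to5$ do this. For $R=\{7,8\}$ we get $(s,t,u)=(1,0,1)$, and we use $7\to8$. Nothing can be settled in the other two boxes. At this point
$$S=\langle X_1,Z_4,X_7\rangle\oplus\langle X_{5689},\,X_{23},\,Z_{2356},\,Z_{58},\,Z_{69}\rangle.$$
The root receives the six qubits $2,3,5,6,8,9$, which form a set of cut rank zero. The gates $3\to2$, $5\to8$, $6\to9$, $5\to6$ and $2\to6$, in this order, give
$$S=\langle X_1,X_3,X_5,X_7,Z_4,Z_6,Z_8,Z_9\rangle.$$
Hadamard gates on $1,3,5,7$ finish the computation. The inverse circuit is an encoder with input qubit $2$.

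The case $t>0$ occurs for the repetition code, which is generated by the operators $Z_{ab}$ on adjacent sites. There $R=\{1,2,4,5\}$ gives $\pi_R(S)=\langle Z_1,Z_2,Z_4,Z_5\rangle$ and $(s,t,u)=(3,1,0)$. The form vanishes on $\pi_R(S)$, and yet one qubit has to wait in the buffer.

\section{Correctness of the algorithm}\label{sec:correct}

Three lemmas describe the effect of the procedures. The first says where \texttt{Gather} takes the qubits and which sites it uses.

\begin{lemma}\label{lem:gather}
Suppose that $F$ meets at most $\rho$ rows and at most $\rho$ columns, and that the sides of $B$ are at least $\rho$. Then \texttt{Gather}$(F,B)$ moves the qubits of $F$ into $\In(B,\rho)$. It acts only on sites of $B$ that can be reached from $F$ by zero or more inward steps.
\end{lemma}

The other two are the invariants of the recursion and of the main loop.

\begin{lemma}\label{lem:collapse}
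Suppose that no gate has acted on $B$ when \texttt{Collapse}$(B)$ is called. Then all calls to \texttt{Reduce} made during this call are legal, all its gates lie in $B$, and at its end all active qubits of $B$ lie in $P(B)$.
\end{lemma}

\begin{lemma}\label{lem:stage}
Let $D=2$ and $1\leq j\leq J+1$. After stages $2,\ldots,j$, all calls to \texttt{Reduce} have been legal, no gate has acted on $K_j$, and all active qubits outside $K_j$ lie in $P_j$.
\end{lemma}

We first explain why the lemmas suffice.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:area} (Correctness)]
Apply Lemma~\ref{lem:collapse} to $B=\Lambda$ if $D\geq3$, and Lemma~\ref{lem:stage} to $j=J+1$ if $D=2$. In both cases every qubit is settled before the final one-qubit gates. Thus $\pi_{\{v\}}(S)=S_{\{v\}}$ for all $v$, and so $S=\bigoplus_v S_{\{v\}}$. Each summand is isotropic and hence has dimension at most one. The stabilizer group is therefore generated by signed one-qubit Pauli operators on distinct qubits, and the final gates turn each of them into $+Z$. The code space has now been mapped onto the space in which these qubits are $|0\rangle$ and the others are arbitrary. So the inverse circuit is an encoder. There are $O(L^D)$ calls to the procedures, and each takes polynomial time.
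\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gather}]
The $i$th innermost qubit of $F$ in a row is no further in than the $i$th innermost site, so it slides inward or stays put. Its path contains neither the destinations of the earlier qubits nor the starting sites of the later ones. After the rows have been treated, the qubits thus lie in the $\rho$ innermost columns, and each column contains at most $\rho$ of them. The same argument, applied to the columns, places them in the $\rho$ innermost rows.
\end{proof}

Since \texttt{Gather} is a permutation of the qubits, it carries active qubits to active qubits and settled qubits to settled qubits.

\begin{proof}[Proof of Lemma~\ref{lem:collapse}]
We use downward induction on the level $j$ of $B$. The children of $B$, if any, are disjoint, so the induction hypothesis applies to each of them in turn. It follows that every gate produced before the call \texttt{Reduce}$(B,W,P(B))$ lies inside $B$ or outside $B$. By Lemma~\ref{lem:cutrank}(b), $\lambda(B)$ still has its initial value. This is at most $b_j$, and it is $0$ if $B=\Lambda$. Hence condition (i) holds. It remains to verify (ii), which is immediate for a leaf. So let $j<J$.

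\smallskip
\noindent\textbf{Case 1 ($D\geq3$).} The active qubits of $B$ lie in the sets $P(B')$ of the children. Thus $R$ consists of top qubits of $W=B$, and $|R|\leq(2^D+1)b_j\leq|B|/3$ by~\eqref{eq:parameters}.

\smallskip
\noindent\textbf{Case 2 ($D=2$).} Once the children have been collapsed, the active qubits of $B$ are top qubits in four squares of side $\rho_{j+1}$. Two children with the same rows have the same innermost rows, and likewise for columns. So the active qubits meet at most $2\rho_{j+1}\leq2\rho_j$ rows and at most as many columns. As $2\rho_j\leq\ell_j/2$, Lemma~\ref{lem:gather} shows that they are moved into $W=\In(B,2\rho_j)$, which also contains $P(B)$. Finally, $|R|\leq5b_j\leq\frac54\rho_j^2\leq|W|/3$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stage}]
For $j=1$ there is nothing to prove, as $K_1=\Lambda$. Let $j\geq2$, assume the statement for $j-1$, and let $i=\min\{j,J\}$. Note that $\rho_{j-1}\leq2\rho_i$ and $b_{j-1}\leq2b_i$.

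The boxes collapsed in stage $j$ are disjoint and lie in $K_{j-1}$, where no gate has acted. So Lemma~\ref{lem:collapse} applies to each of them. Afterwards, every active qubit outside $K_j$ lies in $P_{j-1}$ or in the set $P(B)$ of one of these boxes. In a quadrant, these qubits are covered by one square of side $\rho_{j-1}$ and at most three squares of side $\rho_i$. They therefore meet at most $5\rho_i$ rows and at most $5\rho_i$ columns.

We have $5\rho_i\leq\ell_i/2\leq\ell_2/2$. Hence $W=\Mid(5\rho_i)$ lies in the union of the four central boxes of level $2$, and it is disjoint from $K_2\supseteq K_j$. By Lemma~\ref{lem:gather}, the calls to \texttt{Gather} move all active qubits outside $K_j$ into $W$. An inward step never enters $K_j$ from outside, so these calls do not act on $K_j$.

No gate has acted on $K_j$ so far. For $j\leq J$, parts (a), (b) and (c) of Lemma~\ref{lem:cutrank} then give
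$$\lambda(\Lambda\setminus K_j)=\lambda(K_j)\leq4b_j=|P_j|,$$
while for $j=J+1$ the cut rank is $0$. This is condition (i) for the last line of the stage. For (ii), the set $R$ consists of top qubits of $W$, and
$$|R|\leq12b_i+4b_{j-1}+4b_i\leq24b_i\leq6\rho_i^2\leq|W|/3.$$
So the call is legal. Its gates lie in $W$, and it leaves all active qubits outside $K_j$ in $P_j$.
\end{proof}

\section{Depth of the circuit}\label{sec:depth}

In the upper bounds, constants may depend on $D$, $q$ and $\alpha$. We ignore the final one-qubit gates, which add one layer.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:area} (Upper bound for $D\geq3$)]
The call to \texttt{Reduce} for a box of level $j<J$ applies Lemma~\ref{lem:synthesis} with $m=O(\ell_j^{D-1})$ and $|W|\geq(\ell_j/2)^D$. Its depth is
$$O\left(\ell_j+\ell_j^{(D-1)/2}+\ell_j^{D-2}\right)=O\left(\ell_j^{D-2}\right).$$
The same bound holds for leaves. Boxes of equal level are disjoint and are treated in parallel. Summing the geometric series over all levels gives depth $O(L^{D-2})$.
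\end{proof}

For $D=2$, every stage sends qubits across a whole quadrant, so running the stages one after another would take too long. We overlap them by using clocks that are shifted from site to site, as in the retiming of systolic circuits~\cite{LS91}. The \emph{height} of a site is its distance to the nearest corner,
$$h(x_1,x_2)=\min\{x_1-1,L-x_1\}+\min\{x_2-1,L-x_2\}.$$
We have $0\leq h\leq L-1$. The heights of adjacent sites differ by at most one, and an inward step increases the height by exactly one.

A \emph{schedule} of a sequence of gates assigns an integer time $\theta(g)$ to each gate $g$, so that $\theta(g)<\theta(g')$ whenever $g$ precedes $g'$ and they share a qubit. Grouping the gates by time then gives a layered circuit for the same unitary. For an integer $\tau\geq 0$, the sequence has \emph{lag} at most $\tau$ if it has a schedule with
$$h(v)<\theta(g)\leq h(v)+\tau\quad\text{for every gate $g$ and every site $v$ on which $g$ acts.}$$
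We use four facts about lags.
\begin{itemize}
\item[(I)] Sequences of lag at most $\tau$ and $\tau'$ have a concatenation of lag at most $\tau+\tau'$. Indeed, add $\tau$ to all times in the second sequence.
\item[(II)] Sequences of lag at most $\tau$ on pairwise disjoint sets of sites have a concatenation of lag at most $\tau$.
\item[(III)] A circuit of depth $T$ inside a box $W$ with sides at most $\rho$ has lag at most $T+2\rho$. Indeed, give its $r$th layer the time $r+\max_{v\in W}h(v)$.
\item[(IV)] A slide along an inward path $v_0,\ldots,v_r$ has lag at most $2$, whatever its length. Indeed, give the swap of $v_i$ and $v_{i+1}$ the time $h(v_i)+2=h(v_{i+1})+1$.
\end{itemize}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:area} (Upper bound for $D=2$)]
Under the hypothesis of Lemma~\ref{lem:gather}, \texttt{Gather} performs at most $\rho$ slides in each row and then at most $\rho$ in each column. By (I), (II) and (IV), its lag is at most $4\rho$.

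Consider a box of level $j<J$. By the proof of Lemma~\ref{lem:collapse}, its call to \texttt{Gather} has lag $O(\rho_j)$. Its call to \texttt{Reduce} treats $O(\ell_j)$ qubits in a square of side $2\rho_j$. By Lemma~\ref{lem:synthesis}, this takes depth
\begin{equation}\label{eq:reduce2}
O\left(\rho_j+\sqrt{\ell_j}+\ell_j^2/\rho_j^2\right)=O\big(\ell_j^{2/3}\big),
\end{equation}
and by (III) the lag is of the same order. A leaf has constant lag. By (I) and (II), a complete call to \texttt{Collapse} at level $j$ has lag $O\big(\sum_{r\geq j}\ell_r^{2/3}\big)=O\big(\ell_j^{2/3}\big)$.

By the proof of Lemma~\ref{lem:stage}, the same estimates apply to the last two lines of \texttt{Stage}. Hence there is a constant $c$ such that, for $2\leq j\leq J+1$, stage $j$ has lag at most an integer $\tau_j\leq c\,\ell_j^{2/3}$. Let
$$\sigma_j=\tau_j+\tau_{j+1}+\cdots+\tau_{J+1}\leq3c\,\ell_j^{2/3},\qquad\sigma_{J+2}=0.$$
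Subtract $\sigma_j$ from all times in the schedule of stage $j$. A gate $g$ of this stage that acts on the site $v$ now satisfies
\begin{equation}\label{eq:window}
h(v)-\sigma_j<\theta(g)\leq h(v)-\sigma_{j+1}.
\end{equation}
For a fixed site, these intervals are disjoint and follow each other in the order of the stages. We have thus obtained a schedule of the whole sequence.

By~\eqref{eq:window}, all times are at most $L-1$. For $j\leq J$, stage $j$ acts only outside $K_j$, by Lemma~\ref{lem:stage}, and every site outside $K_j$ has height at least $\lfloor\ell_j\rfloor\geq\ell_j/2$. So the times of this stage exceed
$$\ell_j/2-3c\,\ell_j^{2/3}\;\geq\;\min_{x\geq0}\left(x/2-3c\,x^{2/3}\right),$$
which is a finite constant. The times of stage $J+1$ exceed $-\sigma_{J+1}$, and $\sigma_{J+1}=O(1)$ because $\ell_{J+1}<\ell^\ast$. The depth is therefore $L+O(1)$.

Finally, we count gates. For a box of level $j$, \texttt{Gather} slides $O(\ell_j)$ qubits over distance $O(\ell_j)$, and \texttt{Reduce} uses $O(\rho_j^2\ell_j^{2/3})=O(\ell_j^2)$ gates by~\eqref{eq:reduce2}. Each of the $O(\log L)$ levels thus contributes $O(L^2)$ gates. The last two lines of stage $j$ use $O(\ell_jL)$ gates, which adds up to $O(L^2)$.
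\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:area} (Lower bounds)]
For Theorem~\ref{thm:main}, take the repetition code on the top qubits, with all other qubits fixed to $|0\rangle$. It has range $1$ and $k=1$, so any encoder maps some product state to the code state in which the top qubits are $(|0\cdots0\rangle+|1\cdots1\rangle)/\sqrt2$. In this state, the top qubits $u$ and $v$ of two opposite corners satisfy $\langle Z_uZ_v\rangle=1$ and $\langle Z_u\rangle=\langle Z_v\rangle=0$. If the depth $T$ satisfied $2T<D(L-1)$, then $Z_u$ and $Z_v$, conjugated back through the circuit, would have disjoint supports. Their expectations would then multiply, a contradiction.

For Theorem~\ref{thm:area}, let $n=L^D$ and $m=aL^{D-1}$, so that $4\leq m\leq n$. Put the qubits outside the slab $[L]^{D-1}\times[a]$ in the state $|0\rangle$, and put the $m$ qubits of the slab in a graph state
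$$2^{-m/2}\sum_{x\in\F_2^m}(-1)^{f(x)}|x\rangle,\qquad f(x)=\sum_{i<j}\gamma_{ij}x_ix_j.$$
There are $2^{m(m-1)/2}\geq2^{m^2/4}$ choices of $f$. A box with sides at most $\ell$ contains at most $a\ell^{D-1}$ active qubits, each of cut rank at most $2$. By Lemma~\ref{lem:cutrank}(c), all these states obey an area law with coefficient $2a$. A nonconstant quadratic polynomial over $\F_2$ takes each value on at least a quarter of the points. Hence two of our states have inner product at most $1/2$ in absolute value, and trace distance at least $\sqrt3/2$.

A Clifford layer is specified, up to phase, by a bounded number of choices per qubit. So local Clifford circuits of depth at most $T$ prepare at most $2^{O(nT)}$ states. Next consider arbitrary local circuits with $T$ layers, some possibly empty, where $1\leq T\leq n$. The one- and two-qubit unitaries have a $\frac{1}{10nT}$-net, in operator norm, of size $n^{O(1)}$. Rounding each gate to the net moves the output by at most $1/10$ in trace distance, and there are $2^{O(nT\log n)}$ rounded circuits. As $2(\frac14+\frac1{10})<\frac{\sqrt3}{2}$, circuits that approximate different states of our family to within $1/4$ have different roundings.

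Choose $\varepsilon>0$ small enough in terms of $D$. Then at most $2^{m^2/16}$ of our states have a Clifford circuit of depth at most $\varepsilon m^2/n$, and at most $2^{m^2/16}$ can be approximated in depth at most $\varepsilon m^2/(n\log n)$. Since $2\cdot2^{m^2/16}<2^{m^2/4}$, some state is of neither kind. The result follows from $m^2/n=a^2L^{D-2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inputs}]
The set $Q=[L]^D\times[q]$ is itself a grid, so any permutation of the qubits has a local circuit of depth $O(L)$~\cite{ACG94}. Preceding the encoder of Theorem~\ref{thm:main} by a permutation gives the first assertion. Changing the logical Pauli operators amounts to a Clifford unitary on the $k$ inputs. We may assume that $L$ is large, so that $k\leq L^D/3$. Move the inputs to top qubits, apply Lemma~\ref{lem:synthesis} with $W=\Lambda$, and move them back. This takes depth $O(L+\sqrt k+k^2/L^D)=O(L)$.
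\end{proof}

Two questions remain. The states in Theorem~\ref{thm:area} need not have local generators, so we do not know whether $L^{D-2}$ is optimal for local codes when $D\geq4$. For $D=3$, that theorem shows that the coefficient of $L$ must grow with $\alpha$. We do not know whether it must also grow with the range of a local code.

\appendix

\section{Proof of Lemma~\ref{lem:synthesis}}

Only top qubits are used here, so we identify them with the sites of $W$. We may assume that $m\geq1$. We start with a routing statement, based on the swap networks used in~\cite{KMS07,Maslov07}.

\begin{claim}\label{claim:groups}
Suppose that we are given disjoint groups of at most $r$ qubits of $W$ each, and a family of commuting two-qubit Clifford gates, each acting within a group. Then the product of the family has a local Clifford circuit inside $W$ of depth $O(\ell+r)$.
\end{claim}

\begin{proof}
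Any permutation of a path with at most $\ell$ vertices can be performed by $\ell$ layers of swaps. Moreover, if $r_1$ and $r_2$ layers suffice for all permutations of two graphs, then $2r_1+r_2$ layers suffice for their Cartesian product~\cite{ACG94}. Both facts are constructive, so any permutation of $W$ takes depth $O(\ell)$.

Move the groups to disjoint segments of a Hamiltonian path of $W$. Reverse all segments in parallel by odd-even transposition sort. This takes at most $r$ layers and swaps every pair of qubits of a group exactly once. Just before a pair is swapped, apply the gates of the family that act on it. The resulting order is immaterial, since the gates commute. Finally, move every qubit of $W$ back to its original site.
\end{proof}

A \emph{CZ stage} is a unitary $|x\rangle\mapsto(-1)^{f(x)}|x\rangle$ on the $m$ given qubits, where $f(x)=\sum_{i<j}\gamma_{ij}x_ix_j$ with $\gamma_{ij}\in\F_2$. The next fact is known, with better constants, from Bravyi, Maslov and Nam~\cite{BMN22}. We include a short derivation.

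\begin{claim}\label{claim:cz}
Up to phase, every Clifford unitary is a product of a bounded number of CZ stages and layers of one-qubit Clifford gates.
\end{claim}

\begin{proof}
By~\cite[Theorem~8]{AG04}, a Clifford unitary is a product of a bounded number of one-qubit layers and CNOT circuits. It is determined by its symplectic matrix up to a phase and a Pauli operator, which is a one-qubit layer. So it suffices to realize the symplectic matrix $\operatorname{diag}(M,M^{-T})$ of a CNOT circuit.

Over any field, there is a nonsingular symmetric matrix $\Gamma$ with $\Gamma M=M^T\Gamma$~\cite{TZ59}, and one can be computed from the rational canonical form of $M$. Thus $M=\Gamma_1\Gamma_2$, where $\Gamma_1=\Gamma^{-1}$ and $\Gamma_2=\Gamma M$ are symmetric and nonsingular. For any symmetric nonsingular $\Gamma$ over $\F_2$, put
$$\Omega(\Gamma)=\begin{pmatrix}I&\Gamma\\0&I\end{pmatrix}\begin{pmatrix}I&0\\\Gamma^{-1}&I\end{pmatrix}\begin{pmatrix}I&\Gamma\\0&I\end{pmatrix}=\begin{pmatrix}0&\Gamma\\\Gamma^{-1}&0\end{pmatrix}.$$
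Each of the three factors is realized by a CZ stage and a layer of phase gates, possibly conjugated by a layer of Hadamard gates. The claim follows from
$$\Omega(\Gamma_1)\,\Omega(\Gamma_2^{-1})=\operatorname{diag}(\Gamma_1\Gamma_2,\,\Gamma_1^{-1}\Gamma_2^{-1})=\operatorname{diag}(M,M^{-T}).\qedhere$$
\end{proof}

It remains to implement one CZ stage. Let
$$p=\min\left\{\lceil\sqrt m\,\rceil,\ \left\lfloor\frac{|W|}{3m}\right\rfloor\right\}\geq1,\qquad b=\lceil m/p\rceil\leq\sqrt m+\frac{6m^2}{|W|}+1.$$
Fix a map $\kappa:[m]\to[p]$ that takes each value at most $b$ times. Since $m+2pm\leq|W|$, we may choose $2pm$ further qubits of $W$. In the computational basis, denote their values by $y_{i,\mu}$ and $z_{i,\mu}$, where $i\in[m]$ and $\mu\in[p]$, and denote the values of the given qubits by $x_i$.

Let $E_y$ be the product of the CNOT gates that add $x_i$ to $y_{i,\mu}$, over all $i$ and $\mu$, and define $E_z$ in the same way. The gates of $E_y$ commute and act within $m$ disjoint groups of size $p+1$, and so do those of $E_z$. Let $G$ be the product of CZ gates that multiplies each basis state by $(-1)^{g(y,z)}$, where
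$$g(y,z)=\sum_{i<j}\gamma_{ij}\,y_{i,\kappa(j)}\,z_{j,\kappa(i)}.$$
For $\mu,\nu\in[p]$, form the group
$$\{y_{i,\nu}:\kappa(i)=\mu\}\cup\{z_{j,\mu}:\kappa(j)=\nu\}.$$
These groups are disjoint and have size at most $2b$. The gate for the pair $i<j$ acts within the group indexed by $(\kappa(i),\kappa(j))$. By Claim~\ref{claim:groups}, each of $E_y$, $E_z$ and $G$ has depth
$$O(\ell+p+b)=O\left(\ell+\sqrt m+m^2/|W|\right).$$

We cancel the unknown values $y$ and $z$ by toggling, as is customary with borrowed qubits~\cite{Barenco95}. Apply
$$G,\ E_y,\ G,\ E_z,\ G,\ E_y,\ G,\ E_z$$
in this order, and write $\tilde x_{i,\mu}=x_i$. Every basis state returns to itself, multiplied by $-1$ raised to the power
$$g(y,z)+g(y+\tilde x,z)+g(y+\tilde x,z+\tilde x)+g(y,z+\tilde x).$$
As $g$ is bilinear, this sum equals $g(\tilde x,\tilde x)=f(x)$, which does not depend on $y$ or $z$. The circuit is therefore exactly the CZ stage tensored with the identity. Every step above can be computed in polynomial time, and Claim~\ref{claim:cz} completes the proof of the lemma. \qed

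\end{document}
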